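\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\addtocounter{section}{-1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\uG}{\underline{\mathcal{G}}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
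\newcommand{\fl}{\mathrm{fl}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\title[Wildly ramified local models]{Regular resolutions of wildly ramified local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct equivariant regular resolutions with normal crossings special fiber for local models of Weil restricted groups, without extending the reflex field. The Weil restriction may be wildly ramified, provided that its ramification index is not divisible by $p^2$. As an application we obtain regular models of Hilbert modular varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$, and let $F_1,\dots,F_h$ be finite extensions of $K$. Let $G_j$ be a connected reductive group over $F_j$ which splits over a tamely ramified extension of $F_j$, and assume that $p$ does not divide the order of $\pi_1(G_{j,\der})$. Put
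\[
G=\prod_{j=1}^h\Res_{F_j/K}G_j .
\]
Fix a parahoric group scheme $\cG$ of $G$, a conjugacy class $\mu$ of minuscule cocharacters, and a finite extension $E$ of its reflex field, for instance the reflex field itself. Extending the work of G.~Pappas and X.~Zhu \cite{PZ}, B.~Levin \cite{Le} attaches to these data a \emph{local model} $M$. It is a flat projective $\cO_E$-scheme with an action of $\cG$. Its generic fiber $X$ is the flag variety of type $\mu$, and its special fiber is a union of Schubert varieties in a twisted affine flag variety. Local models describe the singularities of Shimura varieties with parahoric level. A conjecture of Pappas (cf.\ \cite{Pa}, \cite{YZZ2}) predicts that they have equivariant regular resolutions whose special fiber is a possibly non-reduced divisor with normal crossings. We study this problem when the $F_j$ are wildly ramified.

\begin{thm}\label{main}
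Assume that none of the ramification indices $e(F_j/K)$ is divisible by $p^2$. Then there is a projective $\cG$-equivariant morphism of $\cO_E$-schemes $\widetilde M\to M$ with the following properties:\smallskip\\
\emph{(i)} It is an isomorphism on generic fibers, and it has a relatively ample divisor supported in the special fiber.\smallskip\\
\emph{(ii)} The scheme $\widetilde M$ is regular, and its reduced special fiber is a divisor with strict normal crossings.
\end{thm}

Regular or toroidal resolutions of special families of local models have been constructed by G.~Faltings \cite{Fa}, A.~Genestier \cite{Ge}, U.~G\"ortz \cite{Go}, N.~Kr\"amer \cite{Kr} and recently by J.~Yang, I.~Zachos and Z.~Zhao \cite{YZZ1}, \cite{YZZ2}, among others. For Weil restrictions the usual tool is the splitting model of Pappas and M.~Rapoport \cite{PRsplit}. It depends on an ordering of the embeddings of $F_j$, and it is defined over the Galois closure. In the wild case, a return to the reflex field leads to quotients by $p$-groups in residue characteristic $p$, and for these no general resolution theorem is known. We are not aware of an earlier proof of Theorem \ref{main} even for Hilbert modular varieties of odd dimension $p$ at a totally ramified prime $p$.

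\begin{cor}\label{hilbert}
Let $F$ be a totally real field, and let $\mathcal S$ be the Deligne--Pappas model over $\mathbb{Z}[1/n]$ of a Hilbert modular variety for $F$ with full level $n\geq 3$. Assume that $p^2\nmid e(\mathfrak p/p)$ for all primes $p\nmid n$ and all $\mathfrak p\mid p$. Then $\mathcal S$ has a regular blow-up, with center in the ramified fibers, whose reduced fibers over all primes are divisors with strict normal crossings.
\end{cor}

\noindent This applies to all totally real cubic fields, and to all totally real Galois fields of squarefree degree.

\begin{rem}
The theorem allows $p=2$ and every parahoric level. It says nothing about the multiplicities in the special fiber. We do not know how to treat ramification indices divisible by $p^2$, cf.\ Remark \ref{limit}.
\end{rem}

The proof has two parts. The local model lies in an affine Grassmannian over the space of monic polynomials, in the fiber over an Eisenstein polynomial. We blow up Schubert cells in this Grassmannian with suitable weights. This moves all singularities into a simpler scheme, which parametrizes discs containing clusters of roots of the Eisenstein polynomial. No root has to be chosen, because a cell whose type is not divisible by $p$ itself determines a center for the disc. The normalized scheme of discs is a quotient by the wild inertia group, which acts on the discs by translations. In the second part we show that this quotient map becomes flat after a toric blow-up (Proposition \ref{wild}). Regularity then descends.

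Several ideas are borrowed. Weighted blow-ups are used as in \cite{ATW}, in the form given by J.~W{\l}odarczyk \cite{Wl}. Blowing up conical strata in order goes back to R.~MacPherson and C.~Procesi \cite{MP}. Our version is related to V.~Drinfeld's interpolation of a $\Gm$-action \cite{Dr} and to A.~Knutson's orbifold resolution of Richardson varieties \cite{Kn}. The flattening of a wild action is in the spirit of \cite{KL} and \cite{Ro}. The last steps are the torification of D.~Abramovich and A.~J.~de Jong (\cite{AdJ}, cf.\ \cite{AT}) and O.~Gabber's modification theorem \cite{IT}.

\begin{notation}
We denote by $\Lambda$ the ring of integers of a sufficiently large finite unramified extension of $K$, and by $k$ its residue field. For a scheme $Y$ over a discrete valuation ring, $Y^{\fl}$ is the scheme theoretic closure of the generic fiber. A function $f$ on a $\Gm$-scheme has degree $n$ if $f(t\cdot y)=t^nf(y)$. Central cocharacters count as minuscule.
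\end{notation}

\section{Affine Grassmannians over spaces of polynomials}\label{grass}
We begin with the group schemes and Grassmannians from which $M$ is made. After that we single out the Schubert cells which can be blown up.

Let $F$ be one of the $F_j$, let $F_0/K$ be its maximal unramified subextension, and fix a uniformizer of $F$. By \cite[\S\S3, 4]{PZ} and \cite[\S3]{Le}, the parahoric group scheme of $G_j$ is the specialization at this uniformizer of a smooth affine group scheme $\uG$ over $\cO_{F_0}[u]$ with connected fibers. The construction has the following features.\smallskip\\
(G1) There are a pinned split group $H$ with maximal torus $T$ and an integer $e_0$ prime to $p$ such that, with $v^{e_0}=u$,
\[
\uG\otimes\Lambda[u^{\pm1}]=\bigl(\Res_{\Lambda[v^{\pm1}]/\Lambda[u^{\pm1}]}H\bigr)^{\gamma}.
\]
Here $\gamma$ combines a pinned automorphism with $v\mapsto\zeta_{e_0}v$. The descent datum to $\cO_{F_0}$ is the standard one, twisted by a pinned automorphism and by a $\gamma$-invariant element of $H_{\ad}(\Lambda[v^{\pm1}])$ normalizing $T$.\smallskip\\
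(G2) For $\kappa=k$ and $\kappa=\Lambda[1/p]$, the group $\uG\otimes\kappa[[u]]$ is the parahoric group scheme of a rational point $z$ of the apartment $X_*(T_{\ad})^\gamma\otimes\mathbb R$. The point $z$ is independent of $\kappa$ and fixed by the descent datum.\smallskip

The torus $\mathbb S=(T_{\ad}^\gamma)^0\times\Gm$ acts on $\uG\otimes\Lambda[u^{\pm1}]$, the second factor by rescaling $v$. The weight spaces in the Lie algebra are free $\Lambda$-modules. We view the weight of $\xi v^n$, for $\xi$ of weight $\chi$, as the affine function $\psi=\chi+n/e_0$ on the apartment. The Lie algebra of $\uG\otimes\kappa[[u]]$ is the completed sum of the weight spaces with $\psi(z)\geq0$.

Choose a positive multiple $d$ of $e_0$ such that $dz$ is integral. Let $t\in\Gm$ act through $\mathbb S$, moving the points of the line by $u\mapsto t^du$ and acting on the weight space of $\psi$ by $t^{-d\psi(z)}$.

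\begin{lem}\label{rotation}
This action extends to $\uG$ and is defined over $\cO_{F_0}$. The homomorphism $t^{-1}\colon\uG_{t^du}\to\uG_u$ extends over the whole plane $\Spec\Lambda[t,u]$.
\end{lem}

\begin{proof}
The source of this homomorphism is regular and its target is affine. So we have to exclude poles along the two prime divisors $t=0$ and $u=0$ of the source. This can be checked on the completion along the unit section in characteristic $0$, and hence, by the exponential, on Lie algebras. There we have a basis of weight vectors, and the homomorphism multiplies them by $t^{d\psi(z)}$ with $\psi(z)\geq0$. This proves the second assertion, and for invertible $t$ it gives the action on $\uG$.

The twisting element in (G1) has the form $n\eta(v)$ with $n$ constant and $\eta\in X_*(T_{\ad})^\gamma$. Rescaling $v$ by $s$ multiplies it by $\eta(s)$. Hence the descent datum normalizes $\mathbb S$. Its action on $X_*(\mathbb S)\otimes\mathbb R$ restricts to its action on the apartment, placed at height $1/e_0$. Since it fixes $z$, the action of $\Gm$ descends.
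\end{proof}

Let $\cC_e\cong\bA^e_\Lambda$ be the space of monic polynomials of degree $e$. The Grassmannian $\Gr_{\uG}\to\cC_e$ classifies a polynomial $Q$ and a $\uG$-torsor on the line which is trivialized away from $\{Q=0\}$. It is a separated ind-scheme of ind-finite type \cite[\S3]{HR}. The jet group $J$ over $\cC_e$ acts on it, where $J_Q$ consists of the sections of $\uG$ over the completion along $\{Q=0\}$. On a stable closed subscheme of finite type, $J$ acts through the Weil restriction from $\{Q^n=0\}$ for large $n$. We tacitly replace $J$ by this quotient, which is smooth and affine over $\cC_e$.

Let $i$ run through the pairs of an index $j$ and a $K$-embedding of $(F_j)_0$ into $\Lambda[1/p]$. We get group schemes $\uG_i$ over $\Lambda[u]$, and the chosen uniformizers give Eisenstein polynomials $Q_i\in\Lambda[u]$. The fiber of $\prod_i\Gr_{\uG_i}$ over $(Q_i)_i$ descends to $\cO_K$, and its generic fiber is the affine Grassmannian of $G$. The local model $M$ is the closure of the minuscule orbit $X$ in its base change to $\cO_E$ \cite[\S4]{Le}.

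We work in two settings at once. Each consists of a base $\cC$, a Grassmannian $\Gr\to\cC$ with a jet group $J$, and a group $\sA=U\rtimes\Gm$ which acts on all of these and is the unit group of a monoid $\bar\sA=U\times\bA^1$.\smallskip\\
\emph{Setting I.} We take $\cC=\cC_e$, $\Gr=\Gr_{\uG}$ and $U=1$, with the action of Lemma \ref{rotation}.\smallskip\\
\emph{Setting II.} We take $\cC=\cC_p$ (the unordered case) or $\cC=\cC_1^p$ (the ordered case), and $\Gr$ is the Grassmannian of the constant group $H$ over $\cC$. Here $J$ is the jet group of $H_{\ad}$ and $U=\mathbb G_a$. The element $(b,t)\in\bar\sA$ acts on the line by $u\mapsto b+tu$.\smallskip

In both settings $\bar\sA$ acts on $\cC$ by moving the roots, and $\Gm$ contracts $\cC$ to the origin $o$. By pulling back sections, and by Lemma \ref{rotation}, conjugation extends to homomorphisms
\begin{equation}\label{contract}
J_{a\cdot Q}\longrightarrow J_Q,\qquad g\longmapsto a^{-1}ga,\qquad\text{for all }a\in\bar\sA .
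\end{equation}
In particular, the ring of $J_o$ has no elements of positive degree. Below, \emph{stable} means stable under $J$ and $\sA$, and an \emph{orbit} is an orbit of $J$ and $\sA$ together, in a geometric fiber over $\Spec\Lambda$.

\begin{definition}
A $\Gm$-fixed section $x\in\Gr(\Lambda)$ is \emph{good} if the differential of the orbit map $\sA\times J_o\to\Gr$ has the same rank over $k$ and over $\Lambda[1/p]$, and if all weights of $\Gm$ on its cokernel over $k$ are positive.
\end{definition}

\begin{lem}\label{goodI}
In Setting I, every orbit over $o$ meets a good section. A subscheme of finite type meets only finitely many of these orbits.
\end{lem}

\begin{proof}
The geometric fibers over $o$ are twisted affine flag varieties. Their orbits are the Schubert cells, which are indexed by double cosets in the Iwahori--Weyl group, and each Schubert variety has finitely many of them \cite[Lem.~1.3, Prop.~2.8]{Ri}. In both characteristics this group is $X_*(T)_\gamma\rtimes W_H^\gamma$. Each element $w$ has a representative $n_w\in\uG(\Lambda[u^{\pm1}])$ which is a constant times the norm of some $\eta(v)$ with $\eta\in X_*(T)$. It defines an $\mathbb S$-fixed section $x$.

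Let $\mathfrak p\subset\mathfrak g$ be the Lie algebras of $\uG$ over $\kappa[[u]]$ and $\kappa((u))$. The tangent space of the flag variety at $x$ is $\mathfrak g/\Ad(n_w)\mathfrak p$, cf.\ \cite[Thm.~1.4]{PRtw}. So the rank in question is the number of weights with $\psi(z)\geq0>\psi(wz)$, counted with multiplicity. It does not depend on $\kappa$. The weights of the cokernel occur in $\mathfrak g/\mathfrak p$ or in the tangent space of $\cC$ at $o$, and hence are positive.
\end{proof}

In Setting II, let $x_\lambda$ be the section over $o$ given by $\lambda(u)$, for dominant $\lambda\in X_*(T)$.

\begin{lem}\label{goodII}
In the ordered case every $x_\lambda$ is good. In the unordered case $x_\lambda$ is good if $\lambda\notin pX_*(T)$.
\end{lem}

\begin{proof}
The image of $\Lie J_o$ is the tangent space of the Schubert cell, whose dimension is independent of the characteristic. With $\mathfrak h=\Lie H$, the normal space of the cell in the fiber over $o$ is
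\[
\mathfrak h((u))\big/\bigl(\mathfrak h[[u]]+\Ad(\lambda(u))\mathfrak h[[u]]\bigr).
\]
So the weights of the cokernel are positive, as before. It remains to see that the infinitesimal translation raises the rank by one in both characteristics. It moves the point $o$, except in the unordered case in characteristic $p$. There it sends $x_\lambda$ to $\lambda(u-\varepsilon)=\lambda(u)\lambda(1-\varepsilon u^{-1})$. The class of $\lambda\otimes u^{-1}$ in the normal space is non-zero exactly when $\lambda\notin pX_*(T)$.
\end{proof}

Let $\nu_1,\dots,\nu_p$ be dominant minuscule cocharacters of $H$. In the unordered case we require them all to equal one cocharacter $\nu$. The convolution variety of type $(\nu_1,\dots,\nu_p)$ is smooth and projective over $\cC_1^p$. Let $N(\nu_\bullet)$ be its scheme theoretic image in $\Gr$. Its geometric fiber over a separable polynomial is the product of the $p$ minuscule orbits. Let $C(\nu_\bullet)\subset N(\nu_\bullet)$ be the union of the orbits of the $x_\lambda$, where $\lambda\leq\sum\nu_j$ in the ordered case and $\lambda<p\nu$ in the unordered case.

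\begin{lem}\label{cluster}
The set $C(\nu_\bullet)$ is closed, and the sections $x_\lambda$ defining it are good. Its complement in $N(\nu_\bullet)$ is smooth over $\cC$ at all points whose polynomial is separable or has only one root.
\end{lem}

\begin{proof}
The translation map $U\times\Gr_o\to\Gr$ is finite, so $C(\nu_\bullet)$ is closed. Suppose that $\lambda=p\lambda'\leq p\nu$. The group $\pi_1(H)$ has no $p$-torsion, so $\nu-\lambda'$ lies in the coroot lattice and $\lambda'\leq\nu$. As $\nu$ is minuscule, $\lambda'=\nu$. Thus Lemma \ref{goodII} applies.

For smoothness, only the orbit of $x_{p\nu}$ in the unordered case needs an argument. Write the minuscule orbit as $H/P_\nu$, and let $N'$ be its Weil restriction from $\{Q=0\}$ to $\cC_p$. It is smooth over $\cC_p$. A jet $g$ of $H$ fixes the section $\nu(Q)$ of $\Gr$ exactly when $g\bmod Q$ lies in $P_\nu$. This gives a monomorphism $N'\to\Gr$.

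Over $\cC_1^p$ it lifts to the convolution variety, by means of the partial products of the linear factors of $Q$. The lift is a monomorphism between smooth schemes of the same dimension, hence an open immersion. Its image is a union of fibers of the map to $N(\nu_\bullet)$, because the $m$-fold convolution map is injective over the cell of type $m\nu$. So the image $N''$ of $N'$ is open in $N(\nu_\bullet)$, and $N'\to N''$ is proper. A proper surjective monomorphism onto a reduced scheme is an isomorphism. Finally, $N''$ contains the orbit of $x_{p\nu}$.
\end{proof}

\section{Weighted blow-ups of Schubert cells}\label{blowups}
We show that blowing up the orbits of good sections leaves only the singularities of their complement. Throughout we are in Setting I or II.

Let $\mathcal R$ be a finitely generated $\mathbb Z$-graded algebra on a scheme $N$, with $\mathcal R_{\leq0}=\cO_N[t]$ for an element $t$ of degree $-1$. We call
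\[
\Spec\mathcal R\setminus V(\mathcal R_{>0})
\]
a \emph{Rees space} over $N$. If $\mathcal R=\bigoplus I_nt^{-n}$ for a filtration by ideals $I_n$, this is the natural $\Gm$-torsor over the stack theoretic weighted blow-up, cf.\ \cite{Wl}. A \emph{tower} of length $r$ is a composite of $r$ Rees spaces, each of them equivariant for the preceding copies of $\Gm$. It carries an action of $\Gm^r$ and functions $t_1,\dots,t_r$. Towers can be pulled back along any morphism.

\begin{prop}\label{tower}
Let $N\subset\Gr$ be a stable closed subscheme of finite type. Let $C$ be its intersection with the union of the orbits of finitely many good sections. Assume that $C$ is closed, and put $N^\circ=N\setminus C$. For large $r$ there are
\begin{itemize}
\item a tower $\pi\colon Z\to N$ of length $r$, on which $J$ and $\sA$ act fixing the $t_j$,
\item a smooth surjective $J$-equivariant morphism $Z^\sharp\to Z$, which is the identity in Setting I,
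\item a $J$-invariant morphism $b\colon Z^\sharp\to U$ and a morphism $\rho\colon Z^\sharp\to N^\circ$,
\end{itemize}
with the following properties, where $t=t_1\cdots t_r$ and $a=(b,t)\in\bar\sA$.\smallskip\\
\emph{(i)} We have $\{t\neq0\}=\pi^{-1}(N^\circ)=N^\circ\times\Gm^r$, and over this set $\pi=a\cdot\rho$.\smallskip\\
\emph{(ii)} The morphism $(b,t_1,\dots,t_r,\rho)\colon Z^\sharp\to U\times\bA^r\times[N^\circ/J]$ is smooth.\smallskip\\
\emph{(iii)} The tower is compatible with isomorphisms of the data, including those which are semilinear over $\Lambda$.
\end{prop}

\noindent By (ii), $t$ is not a zero divisor. Hence the polynomial of $\pi$ is everywhere obtained by applying $a$ to the polynomial of $\rho$. For the same reason, $g\in J$ changes $\rho$ by the element $a^{-1}ga$ of \eqref{contract}. We need two lemmas.

\begin{lem}\label{slice}
Let $x_1,\dots,x_q$ be good sections of $N$ whose orbit maps have the same rank $j$. There is a $\Gm$-equivariant morphism $\iota\colon S=\Spec B\to N$, where $B$ is non-negatively graded and $S_0=V(B_{>0})$ is the disjoint union of the $x_i$, such that:\smallskip\\
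\emph{(a)} The morphism $\sA\times(J\times_{\cC}S)\to N$, $(a,g,s)\mapsto ag\,\iota(s)$, is smooth.\smallskip\\
\emph{(b)} If $ag\,\iota(s)=\iota(s')$ for points with values in any scheme, and $s\in S_0$, then $s'\in S_0$ and $a\in\Gm$.\smallskip\\
Both properties hold for any finite disjoint union of the schemes constructed in the proof for the given rank $j$.
\end{lem}

\begin{proof}
Let $x$ be one of the sections, with closed point $\bar x$. By the relative form of Sumihiro's theorem \cite[Thm.~20.1]{AHR}, the fixed point $\bar x$ has a $\Gm$-equivariant affine \'etale neighborhood $V$ with trivial residue extension. As $\Lambda$ is henselian, $x$ lifts to a fixed section of $V$. Choose homogeneous functions $f_1,\dots,f_j$ vanishing on $x$ whose differentials at $\bar x$ are independent on the image of the differential of the orbit map. Let $V'\subset V$ be their zero scheme. The morphism $\sA\times(J\times_{\cC}V)\to N$ is smooth, and the $f_l$ have independent differentials on its fiber through $(1,1,\bar x)$. So (a) holds for $V'$ at this point.

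Since $x$ is good, Nakayama's lemma shows that its conormal module in $V'$ has only positive degrees. Therefore the homogeneous elements of degree $\leq0$ in the ideal of $x$ lie in all powers of that ideal, and they vanish near $x$. Let $S_x\subset V'$ be their zero scheme. Its ring is non-negatively graded, with $\Lambda$ in degree $0$. Hence $S_x$ lies in every $\Gm$-stable open subset of $V'$ which contains $\bar x$. It follows that $S_x$ is open in $V'$ and satisfies (a). Put $S=\coprod S_{x_i}$.

By (a), the scheme of all $(a,g,s')$ with $agx=\iota(s')$ is smooth over $\Lambda$. So it suffices to prove (b) for geometric points of characteristic $0$. Let $O$ be the orbit of $x$ in that fiber, and let $s'\in S_{x'}$ map to $O$. Then $x'$ lies in the closure of $O$. Its orbit also has dimension $j$, so $x'\in O$. The functions $f_l$ chosen for $x'$ are local coordinates on $O$, and thus $x'$ is isolated in $\iota^{-1}(O)\cap S_{x'}$. As $\Gm$ contracts $s'$ to $x'$ within this set, $s'=x'$. Finally $a$ fixes $o$, and in characteristic $0$ this means $a\in\Gm$.
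\end{proof}

The lemma shows that the stabilizer of a good section is smooth. So its rank is the dimension of its orbit in both fibers. Let $C_j$ be the union of the $j$-dimensional orbits in $C$, and put $N_j=N\setminus(C_0\cup\dots\cup C_{j-1})$. By semicontinuity of the orbit dimension, $N_j$ is open and $C_j$ is closed in $N_j$.

\begin{lem}\label{onestep}
The assertions of Proposition \ref{tower} hold for $C_j\subset N_j$, with $r=1$ and with $Z^\sharp\to Z$ a $U$-torsor.
\end{lem}

\begin{proof}
Apply Lemma \ref{slice} to the given sections of rank $j$ and to a larger $N$ containing them. Pull the result back to $N$, and call it again $S=\Spec B$. Every orbit meeting $S$ has a point of $S_0$ in its closure, so $S$ maps to $N_j$.

Let $\Spec B'$ be the scheme of all $(a,g,s,s')$ with $ag\,\iota(s)=\iota(s')$. It is a smooth groupoid over $S$, with projections $p_1$ and $p_2$. The group $\Gm$ acts on it, by conjugation on $(a,g)$. By (b), the subscheme $p_1^{-1}(S_0)$ is closed in $\Gm\times J_o\times S_0\times S_0$, so its ring has no positive degrees. Thus every element of $B'_n$ with $n>0$ is a sum of products $p_1^*(f)f'$, where $f\in B_m$ with $m>0$ and $f'\in B'_{n-m}$. By induction $B'_n\subset p_1^*(B_{\geq n})B'$. By symmetry we obtain
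\[
p_1^*(B_{\geq n})B'=B'_{\geq n}B'=p_2^*(B_{\geq n})B'.
\]
Hence the ideals $B_{\geq n}$ descend to stable ideals $I_n$ on the open image of the morphism in (a). For $n>0$ their zero set is the closed set $C_j$, so they extend to $N_j$. By the last sentence of Lemma \ref{slice} they are independent of all choices. Let $Z$ be the Rees space of $\bigoplus I_nt^{-n}$.

Since $\Gm$ normalizes $J$ and preserves $S$, the morphism
\begin{equation}\label{chart}
\Omega=U\times(J\times_{\cC}S)\longrightarrow N_j
\end{equation}
is also smooth. By (b), the $U$-coordinate on $U\times J_o\times S_0$ descends to a morphism $\bar b\colon V(I_1)\to U$. The Cartier divisor $\{t=0\}$ of $Z$ maps to $V(I_1)$. The local morphisms $b\colon Z\to U$ which extend $\bar b$ from this divisor form a $U$-torsor $Z^\sharp\to Z$, where $b_1\in U$ acts by $b\mapsto b+tb_1$. Both $J$ and $\sA$ act on it. Over $\{t\neq0\}$ we have $Z^\sharp=N_{j+1}\times\sA$. There we put $\rho=a^{-1}\cdot\pi$, and (ii) is clear.

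It remains to work over $\Omega$. The map $ft^{-\deg f}\mapsto f$ identifies $\bigoplus B_{\geq n}t^{-n}$ with $B[t]$. So the Rees space of $S$ is $(S\setminus S_0)\times\bA^1$, mapping to $S$ by $(s,t)\mapsto t\cdot s$. Thus $Z^\sharp\times_{N_j}\Omega$ consists of the tuples $(b_0,g,s,t,b_1)$, with $s\in S\setminus S_0$ and with $g$ a jet along the polynomial of $t\cdot s$. In these coordinates
\[
b=b_0+tb_1,\qquad \pi=b_0\,g\,t\,\iota(s),\qquad \rho=b_1^{-1}\,(t^{-1}gt)\,\iota(s).
\]
By \eqref{contract} the last expression is defined at $t=0$ as well, and by (b) it lies in $N_{j+1}$. This extension descends to $Z^\sharp$, because $N$ is separated and $t$ is not a zero divisor.

The morphism in (ii) is now given by $(b_0+tb_1,\;t,\;b_1^{-1}\iota(s))$. It is smooth, because forgetting $g$ is smooth and because $U\times S\to[N_j/J]$ is smooth by \eqref{chart}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
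Take $r$ with $N_r=N^\circ$. We construct the data for $N_j$ by descending induction on $j$. Let $(Z_1,Z_1^\sharp,b_1,t_1,\rho_1)$ be given by Lemma \ref{onestep}, and let $(Z',Z'^\sharp,b',\rho')$ be the data for $N_{j+1}$. Put
\[
Z=(Z_1^\sharp\times_{\rho_1,N_{j+1}}Z')/U,\qquad Z^\sharp=Z_1^\sharp\times_{\rho_1,N_{j+1}}Z'^\sharp,\qquad b=b_1+t_1b',\qquad\rho=\rho'.
\]
The torsor action of $U$ and the actions of the Rees torus $\Gm$, of $J$ and of $\sA$ change $\rho_1$ only by elements of $\sA$ and $J$. Since $Z'$ is equivariant, $Z$ is an equivariant tower over $Z_1$. Assertions (i) and (iii) are clear.

By base change, $Z^\sharp\to U\times\bA^1\times[Z'^\sharp/J]$ is smooth. The smooth morphism (ii) for $Z'^\sharp$ factors through $[Z'^\sharp/J]$, by \eqref{contract}. Composing these with the smooth map $(b_1,t_1,b')\mapsto(b_1+t_1b',t_1)$ gives (ii).
\end{proof}

\section{Quotients of log regular schemes}\label{quotients}
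We treat two quotients, first by a wild Galois action and then by a torus.

Let $\sP\to\cO_Y$ be a chart by a finitely generated saturated monoid. For $y\in Y$, let $\mathsf F\subset\sP$ be the face of elements invertible at $y$, and let $I$ be the ideal generated by $\sP\setminus\mathsf F$. Recall that $Y$ is \emph{log regular} at $y$ if $\cO_{Y,y}/I$ is regular of dimension $\dim\cO_{Y,y}-\rk(\sP/\mathsf F)$. This property implies normality, passes to generizations, and may be checked on a smooth cover. The normalized blow-up of a monomial ideal is again log regular, with the charts given by the corresponding subdivision of the dual cone (\cite{Ka}, \cite[\S4]{Ni}). We call a scheme over a discrete valuation ring \emph{toroidal} if it is log regular for a log structure whose trivial locus is the generic fiber.

Let $\bT$ be a split torus with character group $\sM$, and fix $t_*\in\sM$. A finitely generated saturated submonoid $\sP\subset\sM$ is called \emph{admissible} if $t_*\in\sP$ and $\sP[t_*^{-1}]=\sM$. Let $L/E_1$ be a totally ramified Galois extension of $p$-adic fields with group $P$, and let $\pi_L$ be a uniformizer. The ring
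\[
R_{\sP}=\cO_L[\sP][\omega^{\pm1}]/(\omega t_*-\pi_L)\subset L[\sM]
\]
is log regular for the chart $\sP$. Indeed its generic fiber is $\bT_L$, and the stratum of a face $\mathsf F\not\ni t_*$ is a torus of dimension $\rk\mathsf F+1$ over the residue field. Note that every $c\in L^\times$ equals $t_*^{\val(c)}$ up to a unit of $R_{\sP}$, where $\val(\pi_L)=1$.

Let $\alpha_1,\dots,\alpha_m\in L$ and $\tau_1,\dots,\tau_m\in\sM$ satisfy $(g\alpha_c-\alpha_c)/\tau_c\in R_{\sP}$ for all $g\in P$ and all $c$. Let $P$ act on $L[\sM][z_1,\dots,z_m]$ through $L$. Then it acts on
\[
W_{\sP}=\Spec R_{\sP}[y_1,\dots,y_m],\qquad y_c=(\alpha_c-z_c)/\tau_c .
\]
One may think of $z_c$ and $\tau_c$ as a center and a radius of a disc containing $\alpha_c$.

\begin{prop}\label{wild}
There is a finite set $\Sigma\subset\sM$ with the following property. If $\sP'\supset\sP$ is admissible and some element of $\Sigma$ divides all the others in $\sP'$, then $W_{\sP'}\to W_{\sP'}/P$ is flat, and $W_{\sP'}/P$ is log regular for the chart $\sP'$.
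\end{prop}

\begin{proof}
Let $n=|P|$, and consider the following vectors indexed by $g\in P$:
\[
\epsilon=(g\pi_L/\pi_L)_g,\qquad \beta_c=\bigl((g\alpha_c-\alpha_c)/\tau_c\bigr)_g .
\]
Form the matrix whose columns are the componentwise products $\epsilon^{j_0}\beta_1^{j_1}\cdots\beta_m^{j_m}$ with all exponents in $\{0,\dots,n-1\}$. It has rank $n$, since the entries of $\epsilon$ are distinct. Each column is a vector in $L^n$ times a character. So each non-zero maximal minor is an element of $L^\times$ times a character, and hence is a character up to a unit of $R_{\sP}$. Let $\Sigma$ be the set of these characters.

Let $A$ be the ring of $W=W_{\sP'}$. The union $\Gamma_W\subset W\times W$ of the graphs of the elements of $P$ is the spectrum of the image $A'$ of
\[
A\otimes A\longrightarrow A^n,\qquad f\otimes f'\longmapsto(f\cdot gf')_g .
\]
Since $\cO_L=\cO_{E_1}[\omega t_*]$, the ring $A$ is generated by invariant elements, by $\omega^{\pm1}$ and by the $y_c$. We have $(g\omega)_g=\omega\epsilon$ and $(gy_c)_g=y_c+\beta_c$. So $A'$ is generated as an $A$-algebra by $\epsilon^{\pm1}$ and the $\beta_c$. Each of these satisfies a monic equation of degree $n$ over $A$, and the equation of $\epsilon$ has a unit as its constant term. Hence the columns of our matrix span $A'$ over $A$. One maximal minor divides all the others, so by Cramer's rule $A'$ is free of rank $n$.

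Thus $\Gamma_W$ is finite and flat over $W$ for the first projection, and by symmetry for the second. In particular $\Gamma_W\times_W\Gamma_W$ is the closure of its generic fiber, so transitivity extends from the generic fiber. Hence $\Gamma_W$ is a finite locally free equivalence relation. Its quotient is $\Spec A^P$, and the quotient map is finite locally free \cite[Exp.~V, Thm.~4.1]{SGA3}.

The chart $\sP'$ consists of invariant functions. So each stratum of $W$ is finite and faithfully flat over the subscheme of $W/P$ defined by the same monomials. The latter is therefore regular, of the same codimension.
\end{proof}

Now let $M_1$ be a projective $\cO_{E_1}$-scheme with smooth connected generic fiber $X_1$. A \emph{modification} of $M_1$ is a projective morphism $Y\to M_1$ which is an isomorphism on generic fibers and has a relatively ample line bundle that is trivial on the generic fiber.

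\begin{definition}
A \emph{$\bT$-model} over $M_1$ is a scheme $Z=\Spec_Y\mathcal A$ with generic fiber $X_1\times\bT$. Here $Y$ is a modification of $M_1$, and $\mathcal A$ is a finitely generated $\sM$-graded algebra with invariant part $\cO_Y$. We require that, locally on $Y$, the degrees of the homogeneous units of $\mathcal A$ have finite index in $\sM$.
\end{definition}

\begin{rem}\label{models}
An equivariant Rees space over a $\bT$-model, with $t$ invertible on the generic fiber and $\mathcal R=\cO[t^{\pm1}]$ there, is a $(\bT\times\Gm)$-model. Indeed, locally on $Y$ each homogeneous element of $\mathcal R_{>0}$ has a power which is a unit times a $\bT$-invariant element. So we may take $\Proj(\mathcal R_{\geq0}^{\bT})$ as the new $Y$. For the same reason, blowing up an ideal generated by characters preserves $\bT$-models. So do equivariant finite morphisms which are isomorphisms on generic fibers.
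\end{rem}

The following is torification (\cite{AdJ}, \cite{AT}). We include the proof, in order to have a form which visibly respects all symmetries.

\begin{prop}\label{torify}
Let $Z=\Spec_Y\mathcal A$ be a $\bT$-model. Assume that it is covered by $\bT$-stable open sets which are log regular for admissible monoids $\sP\subset\sM$, and that $t_*$ vanishes exactly on the special fiber. Then the simultaneous normalized blow-up $Y'\to Y$ of the fractional ideals $\chi^{-1}\mathcal A_\chi$, $\chi\in\sM$, is a toroidal modification.
\end{prop}

\begin{proof}
Up to local isomorphism these ideals depend only on $\chi$ modulo a fixed subgroup of finite index. They are trivial on the generic fiber. So $Y'$ exists and is a modification.

Let $y$ be a point of the special fiber of $Y$. Put $A=\mathcal A_y$ and $A_0=\cO_{Y,y}$, and let $\sM_y\subset\sM$ be the group of degrees of homogeneous units. We write monoids additively in this proof. After choosing units for a basis of $\sM_y$, the ring $A$ is finite over the normal ring $A_0[\sM_y]$. The homogeneous non-units generate a prime ideal $\mathfrak m$ with $A/\mathfrak m=\kappa(y)[\sM_y]$, and $\dim A_{\mathfrak m}=\dim A_0$.

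Let $\sP$ be a chart at $\mathfrak m$, and let $\mathsf F$ be its face of units. Choose homogeneous $x_1,\dots,x_l\in\mathfrak m$ which lift a regular system of parameters of the stratum at $\mathfrak m$. Splitting off $\mathsf F$, we realize the monoid
\[
\sQ=(\sP/\mathsf F)\oplus\mathbb Nx_1\oplus\dots\oplus\mathbb Nx_l
\]
by homogeneous elements of $A$. Its rank is $\dim A_0$. By the graded Nakayama lemma, $\sQ\setminus0$ generates $\mathfrak m$, and $\sQ$ generates $A$ over $A_0[\sM_y]$. For $\chi\in\sM/\sM_y$, let $\sQ_\chi$ be the set of elements of $\sQ$ of degree $\chi$. Then $\sQ_\chi$ generates the $A_0$-module $A_\chi$, up to homogeneous units, and $\sQ_0\setminus0$ generates the maximal ideal of $A_0$. So $A_0$ is log regular for the chart $\sQ_0$, and we are blowing up monomial ideals.

Hence $Y'$ is log regular over $\Spec A_0$. Its charts belong to the cones
\[
\sigma=\{w\colon\sQ\to\mathbb R_{\geq0}\mid w(q_\chi)\leq w(q)\text{ for all }\chi\text{ and all }q\in\sQ_\chi\},
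\]
for the various choices of elements $q_\chi\in\sQ_\chi$.

It remains to remove the horizontal divisors from this log structure. Since $\sP$ generates $\sM$, every $\sQ_\chi$ meets $\sP/\mathsf F$. So the face $w(t_*)=0$, which is spanned by the functionals $e_j$ dual to the $x_j$, is not subdivided. The horizontal divisors therefore belong to the rays $e_j$.

Suppose that $e_j\in\sigma$. Then no $q_\chi$ involves $x_j$. Let $q$ be the $q_\chi$ for $\chi=\deg x_j$, and put $\xi=x_j-q\in\sQ_0^{\mathrm{gp}}$. Then $\xi\geq0$ on $\sigma$ and $e_j(\xi)=1$. For $w\in\sigma$, the functional $w'=w-w(\xi)e_j$ takes the same value on $x_j$ and $q$, and it agrees with $w$ on elements not involving $x_j$. Replacing $x_j$ by $q$ in the elements of each $\sQ_\chi$ shows that $w'\in\sigma$. Thus the chart of $\sigma$ is the direct sum of $\mathbb N\xi$ and the face on which $e_j$ vanishes. Omitting a direct summand $\mathbb N$ from a chart preserves log regularity, since its generator becomes a regular parameter of the stratum. We do this for all $e_j\in\sigma$.
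\end{proof}

\section{Resolution of the local model}\label{resolution}
We apply Proposition \ref{tower} twice, first to separate the clusters of roots and then inside each cluster. From now on no $e(F_j/K)$ is divisible by $p^2$. We suppress the dependence of $H$, $e_0$ and $d$ on $i$, and we use one large $r$ for all towers.

Let $L/E$ be a finite Galois extension which contains $\Lambda$, all roots of the $Q_i$, and the $e_0$-th roots of these. Let $\Gamma$ be its Galois group and $P\subset\Gamma$ the wild inertia subgroup. Put $E_1=L^P$, with uniformizer $\pi_1$, and $M_1=M\otimes\cO_{E_1}$. A \emph{cluster} is an orbit of the absolute wild inertia group of $K$ on the roots of one of the $Q_i$.

\begin{lem}\label{roots}
A cluster has $1$ or $p$ elements, and $P$ acts on it trivially or transitively. Two roots $\alpha,\alpha'$ of $Q_i$ lie in the same cluster if and only if $\alpha/\alpha'\equiv1\bmod\pi_L$. All differences of distinct roots in a cluster $c$ have the same valuation $\delta_c$.
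\end{lem}

\begin{proof}
The size of a cluster is the $p$-part of $e=\deg Q_i$. This gives the first assertion. Wild inertia multiplies $\alpha$ by units congruent to $1$. On the other hand $Q_i(\alpha u)/\alpha^e$ reduces to $u^e-1$, in which the root $1$ has the $p$-part of $e$ as its multiplicity. This gives the second assertion. On a cluster of size $p$, some Galois element $g$ acts as a $p$-cycle. Then $\val(g^j\alpha-\alpha)\geq\val(g\alpha-\alpha)$, and for $p\nmid j$ the roles of $g$ and $g^j$ can be exchanged.
\end{proof}

\subsection{Separation of the clusters}
Let $N_i$ be the scheme theoretic image of $\Gm\times M_1$ in $\Gr_{\uG_i}$. By Lemma \ref{goodI}, Proposition \ref{tower} applies to $N_i$ and its fiber over $o$. We pull the resulting towers back to $M_1$ and form their fiber product. Denote their functions by $t_{ij}$, and put $t_i=\prod_jt_{ij}$. We add one more Rees space, by adjoining $t_*$ and a unit $w$ with $wt_*^{|P|}=\pi_1$. This gives a tower $Z'$ over $M_1$, whose torus $\bT_0$ has the coordinates $t_*$ and $t_{ij}$.

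The morphisms $\rho$ define a map from $Z'$ to the $\cO_{E_1}$-scheme
\[
\cD_0=\bigl\{(t_*,w,t_{ij},Q_i')\;\big|\;wt_*^{|P|}=\pi_1,\ \ w\neq0,\ \ Q_i'\neq o,\ \ t_i\cdot Q_i'=Q_i\bigr\}.
\]
Let $D_0$ be the normalization of $\cD_0^{\fl}$, and put $Z_0=(Z'\times_{\cD_0}D_0)^{\fl}$. By Remark \ref{models} this is a $\bT_0$-model.

Pull back $\prod_i\Gr_{\uG_i}$ and its jet group $J$ to $D_0$ along $(Q_i')_i$. In the generic fiber consider the translate of $X$ by $(t_i^{-1})_i$, and let $M_0$ be its closure. Scheme theoretic closure commutes with smooth base change. So Proposition \ref{tower} (ii) shows that
\begin{equation}\label{first}
\rho\colon Z_0\longrightarrow[M_0/J]\quad\text{is smooth.}
\end{equation}

The roots $\alpha/t_i^d$ of $Q_i'$ are integral over $D_0$. They differ by units and do not vanish simultaneously, so they are units. Since $D_0$ is normal, Lemma \ref{roots} gives a factorization $Q_i'=\prod_cQ_c'$ over $D_0$, indexed by the clusters, into factors with disjoint zero loci. If $P$ acts trivially on $c$, then the roots of $Q_c'$ are functions on $D_0$.

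We claim that the coordinate $u$ has an $e_0$-th root on the completion along $\{Q_c'=0\}$. Put $q=|c|$ and $\beta=\prod_{\alpha\in c}\alpha\in E_1$. The $e_0$-th roots of $\beta$ are fixed by $P$, so the unit $\beta/t_i^{dq}$ has an $e_0$-th root on $D_0$. On each infinitesimal neighborhood of $\{Q_c'=0\}$, the function $(t_i^du)^q/\beta$ generates a finite local $\cO_{E_1}$-algebra, in which it is congruent to $1$. By Hensel's lemma it has a unique $e_0$-th root congruent to $1$. Hence the unit $u^q$ has an $e_0$-th root. As $q$ is prime to $e_0$, the claim follows.

By (G1), such a root identifies $\uG_i$ with $H$ along $\{Q_c'=0\}$. So the Grassmannian over $D_0$ is the product over all clusters of the Grassmannians of $H$ along $Q_c'$. The generic fiber of $M_0$ has a minuscule type $\nu_\alpha$ at the root $\alpha/t_i^d$. Since everything is defined over $E_1$, this type is constant on $P$-orbits.

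\subsection{Blow-ups inside the clusters}
To a cluster $c$ of size $p$ we attach Setting II. We take the ordered case if $P$ acts trivially on $c$, and the unordered case otherwise. Put $N_c=N((\nu_\alpha)_{\alpha\in c})$. By Lemma \ref{cluster}, Proposition \ref{tower} applies to $N_c$ and the subset $C(\nu_\bullet)$. We obtain $Z_c^\sharp\to Z_c\to N_c$, with functions $b_c$, $t_{cj}$ and $t_c=\prod_jt_{cj}$. For a cluster $c=\{\alpha\}$, let $Z_c^\sharp=Z_c=N_c$ be the family of orbits of type $\nu_\alpha$ over $\cC_1$, which is smooth over $\cC_1$.

Let $\cN$ and $\cN^\sharp$ be the pull-backs of $\prod_cN_c$ and $\prod_cZ_c^\sharp$ to $D_0$ along $(Q_c')_c$. Then $M_0=\cN^{\fl}$. Put
\[
Z_1=Z_0\times_{\prod N_c}\textstyle\prod Z_c ,
\]
and let $Z_2$ be the normalization of $Z_1^{\fl}$. It is a $\bT$-model over $M_1$, where the torus $\bT$ has the coordinates $t_*$, $t_{ij}$ and $t_{cj}$.

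The following groups act on $Z_0$: the torus $\bT_0$, the jet group of $M_1$, and $\Gamma/P$. The last one acts by Lemma \ref{rotation} and Proposition \ref{tower} (iii), and it permutes the indices $i$ and the clusters. These groups change the morphisms $Z_0\to N_c$ only by rescalings of the line, by jets of $H_{\ad}$ and by pinned automorphisms of $H$. Hence they act on $Z_1$ and $Z_2$, again by Proposition \ref{tower}. Here $\Gamma/P$ permutes the coordinates of $\bT$, and the jet group commutes with $\bT$.

Consider the scheme of discs
\[
\cD_1=\bigl\{(b_c,t_{cj},Q_c'')_{|c|=p}\;\big|\;(b_c,t_c)\cdot Q_c''=Q_c'\bigr\}
\]
over $D_0$, where in the ordered case the roots of $Q_c''$ are part of the data. Let $D_1$ be the normalization of $\cD_1^{\fl}$.

\begin{lem}\label{discs}
\emph{(i)} The scheme $D_1$ is of the form $W_{\sP}/P$ considered in Proposition \ref{wild}.\\
\emph{(ii)} There is a smooth cover of $Z_2$ which is smooth over $D_1$, compatibly with the characters of $\bT$.
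\end{lem}

\begin{proof}
(i) For each cluster $c$ of size $p$, consisting of roots of $Q_i$, choose $\alpha_c\in c$ and put
\[
\tau_c=t_i^dt_c,\qquad z_c=t_i^db_c,\qquad y_c=(\alpha_c-z_c)/\tau_c .
\]
The generic fiber of $\cD_1$ is $\Spec E_1[\sM][z_c]$. The roots of $Q_c''$ are
\begin{equation}\label{newroots}
y_c+(\alpha-\alpha_c)/\tau_c,\qquad\alpha\in c .
\end{equation}
Let $\sP\subset\sM$ be the saturated monoid generated by
\[
t_*,\qquad t_{ij},\qquad t_{cj},\qquad\bigl(t_*^{\val(\alpha)}/t_i^d\bigr)^{\pm1}\ \text{ for }Q_i(\alpha)=0,\qquad t_*^{\delta_c}/\tau_c .
\]
It is admissible, since all $t_{ij}$ and $t_{cj}$ divide a power of $t_*$. The elements of $\sP$, the units $\omega^{\pm1}$ and the $y_c$ are integral over $\cD_1^{\fl}$. Conversely all coordinates of $\cD_1$ are regular on $W_{\sP}$; note that $b_c=\alpha_c/t_i^d-t_cy_c$. As $W_{\sP}$ is normal, it is the normalization of $\cD_1^{\fl}\otimes\cO_L$. Taking invariants gives (i).

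(ii) By Lemma \ref{roots}, the differences of the roots \eqref{newroots} are unit multiples of each other. So at each point of $\cD_1^{\fl}$, each $Q_c''$ is separable or has only one root. By Proposition \ref{tower} (ii) and Lemma \ref{cluster}, the $J$-invariant morphism $\cN^\sharp\to\cD_1$ is smooth at all points over $\cD_1^{\fl}$. Therefore $(\cN^\sharp)^{\fl}$ is the preimage of $\cD_1^{\fl}$, and it is smooth over $\cD_1^{\fl}$. It maps to $M_0=\cN^{\fl}$. By \eqref{first}, both morphisms
\[
Z_0\times_{M_0}(\cN^\sharp)^{\fl}\longrightarrow[(\cN^\sharp)^{\fl}/J]\longrightarrow\cD_1^{\fl}
\]
are smooth. In particular the first scheme is flat over $\cO_{E_1}$. It is closed in the smooth cover $Z_0\times_{\cN}\cN^\sharp$ of $Z_1$, and it has the same generic fiber. So it is a smooth cover of $Z_1^{\fl}$. Normalization commutes with smooth base change, and (ii) follows.
\end{proof}

\subsection{Descent to the reflex field}
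We use two known results.\smallskip\\
(A) Let a finite group act on a projective toroidal scheme $Y$ over a $p$-adic ring of integers. Assume that the action is free on the generic fiber and that the inertia groups have order prime to $p$. Then there is an equivariant sequence of normalized blow-ups, with centers in the special fiber, after which the quotient is toroidal. The sequence is functorial for smooth surjective equivariant morphisms which preserve inertia groups. This is Gabber's theorem \cite[Thms.~1.1, 3.2, 5.6.1]{IT}.\smallskip\\
(B) A toroidal scheme becomes regular, with normal crossings special fiber, after a sequence of log blow-ups which is functorial for smooth surjective morphisms \cite[Thm.~3.4.9]{IT}, cf.\ \cite{Ni}. Blowing up the strata in order of increasing dimension makes the crossings strict.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be the set given by Proposition \ref{wild} for $D_1$. After multiplying by a power of $t_*$ we may assume that $\Sigma\subset\sP$. Let $Z_3\to Z_2$ be the normalized blow-up of the product of the ideals generated by the $\Gamma$-conjugates of $\Sigma$. The same blow-up of $D_1$ is covered by schemes $W_{\sP'}/P$ to which Proposition \ref{wild} applies. By Lemma \ref{discs} (ii), the standard charts of $Z_3$ are therefore log regular for these monoids $\sP'$.

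Thus $Z_3$ is a $\bT$-model as in Proposition \ref{torify}, and we obtain a toroidal modification $Y'\to M_1$. By construction $\Gamma/P=\Gal(E_1/E)$ and the jet group of $M_1$ act on $Y'$. On the generic fiber the jet group acts through $\cG$, because $\mu$ is minuscule. By flatness it does so on all of $Y'$.

The extension $E_1/E$ is tamely ramified, so (A) applies to the action of its Galois group on $Y'$. The resulting quotient is a toroidal modification of $M$. Applying (B) to it, we obtain $\widetilde M$. The centers of all these blow-ups are $\cG$-stable, by functoriality applied to the action and to the projection $\cG\times Y\to Y$ at each stage $Y$. Quotients by finite groups commute with flat base change, so $\cG$ acts on $\widetilde M$. Finally, a composite of modifications is a modification, and this gives (i).
\end{proof}

\begin{rem}\label{limit}
Proposition \ref{wild} holds for an arbitrary group $P$. The essential use of the hypothesis on $e(F_j/K)$ is in Lemma \ref{cluster}. For $H=\GL_2$ and a cluster of $p^2$ roots of type $(1,0)$, the boundary of the Schubert variety contains the cell of type $(p^2-p,p)$. In characteristic $p$ its fixed point is also fixed by the infinitesimal translation, so the corresponding section is not good. Our method gives no result in this case.
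\end{rem}

\section{Applications to some Shimura varieties}
We transport the resolution along a local model diagram, and then turn to Hilbert modular varieties.

\begin{cor}\label{diagram}
In the situation of Theorem \ref{main}, let $\mathcal S$ be an $\cO_E$-scheme of finite type with a smooth morphism $\mathcal S\to[M/\cG]$. Then there is a modification $\widetilde{\mathcal S}\to\mathcal S$ such that $\widetilde{\mathcal S}$ is regular and its reduced special fiber is a divisor with strict normal crossings.
\end{cor}

\begin{proof}
Put $\widetilde{\mathcal S}=\mathcal S\times_{[M/\cG]}[\widetilde M/\cG]$. The group $\cG$ is smooth with connected fibers, so it preserves each component of the special fiber of $\widetilde M$. Hence the ample divisor of Theorem \ref{main} (i) descends, and $\widetilde{\mathcal S}$ is a projective $\mathcal S$-scheme. The components descend to regular divisors, and the remaining assertions can be checked on a smooth cover.
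\end{proof}

\begin{proof}[Proof of Corollary \ref{hilbert}]
By \cite[\S\S2, 3]{DP}, the scheme $\mathcal S$ is flat and normal, and it is smooth away from the ramified primes. Let $p\nmid n$ be ramified, and write $F\otimes\mathbb Q_p=\prod_jF_j$. The local model of \cite{DP} classifies the $\cO_F$-stable Lagrangian direct summands of $(\cO_F\otimes R)^2$ for $\mathbb Z_p$-algebras $R$. It is flat, so it is the closure of its generic fiber. Hence it is the scheme $M$ for $G_j=\GL_2$, for $\cG=\Res_{\cO_F\otimes\mathbb Z_p/\mathbb Z_p}\GL_2$, and for $\mu$ of type $(1,0)$ at every embedding. Here $E=\mathbb Q_p$.

The Hodge filtration defines a smooth morphism $\mathcal S\otimes\mathbb Z_p\to[M/\cG]$, so Corollary \ref{diagram} applies. As $\mathcal S$ is normal, the resulting modification is the blow-up of an ideal which contains a power of $p$. Such an ideal comes from $\mathcal S$. We blow up the product of these ideals over the finitely many ramified primes.
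\end{proof}

\end{document}
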